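\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\sF}{\mathsf F}
\newcommand{\sg}{\mathsf g}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\LS}{Lopatinski\u{\i}-\v{S}apiro}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Controllability of the Stefan problem with surface tension]{Controllability of the Stefan problem with surface tension in a general geometry}
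\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-phase and two-phase Stefan problems with the Gibbs-Thomson law, in any dimension $d\ge2$, controlled by a heat source in an arbitrary open set. We prove that the temperature and the free boundary can be steered exactly, in any time and with no smallness assumption, from one smooth trajectory to any other with an isotopic interface. In the one-phase case the isotopy has to keep the liquid in contact with the control region. In the two-phase case, if one phase of the target misses the control region, we assume that an explicit elliptic operator on the target interface is injective; without this assumption we obtain approximate controllability. The proof rests on a Carleman estimate across the interface for the adjoint linearized system. It gives a local result, which is then made global by an approximation argument.
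\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega$ be a smooth bounded connected open subset of $\R^d$ or of $\mathbb T^{d-1}\times\R$, with $d\ge2$. An \emph{interface} is a compact hypersurface $\Gamma\subset\Omega$ without boundary that splits $\Omega$ into two connected open sets $\Omega_\pm$, the \emph{phases}, one on each of its sides. We denote by $\nu$ the unit normal pointing into $\Omega_+$, by $H=\operatorname{div}_\Gamma\nu$ the mean curvature, and by $V$ the normal velocity of a moving interface. We write $\jump{a}=a_+-a_-$ on $\Gamma$. The Stefan problem with surface tension reads
\begin{equation}\label{eq:stefan}
\begin{cases}
c_\pm\pa_t\theta_\pm-k_\pm\Delta\theta_\pm=f&\text{in }\Omega_\pm(t),\\
\theta_\pm+H=0&\text{on }\Gamma(t),\\
V+\jump{k\pa_\nu\theta}=0&\text{on }\Gamma(t),\\
\theta=\theta_b&\text{on }\pa\Omega.
\end{cases}
\end{equation}
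It models melting and solidification, and the second equation is the Gibbs-Thomson law. The constants $c_\pm$, $k_\pm$ are positive and $\theta_b$ is a given smooth function. The surface tension and the latent heat are set equal to one by scaling. The unknown is the pair $(\theta,\Gamma)$. The control $f$ is supported in a given nonempty open set $\omega\subset\Omega$.

The \emph{one-phase problem} is obtained by deleting $\theta_-$ and all terms with the subscript $-$. In that case only $\Omega_+$ is called a phase. We treat the two problems together. The question is whether a localized heat source can prescribe exactly both the temperature and the shape of the free boundary at a given time.

\subsection{On the control of Stefan problems}

For the well-posedness of Stefan problems with surface tension we refer to \cite{EPS,PS}. Most controllability results for Stefan problems are set in dimension one, where the free boundary is a point. Local controllability to trajectories of the one-phase problem is proven in \cite{BFS}, and local null controllability of the two-phase problem, with one control in each phase, in \cite{AFLS}. In higher dimension and without surface tension, \cite{LY} treats radial solutions, \cite{DF} controls the temperature alone in a regularized model, and \cite{Barbu} is concerned with the mushy region.

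The closest result is due to B.~Geshkovski and D.~Maity \cite{GM}. They prove the local null controllability of the one-phase problem \eqref{eq:stefan} in a two-dimensional periodic strip, near the flat equilibrium. Their proof uses Fourier series in the periodic variable. They point out that no Carleman estimate is available for the adjoint system, and they leave open other geometries, the nonlinear problem for $d\ge3$, and any global result, even in large time. We answer these questions for smooth data. We also treat nonstationary targets, and the two-phase problem, for which we know of no earlier exact controllability result.

\subsection{Method}

We start from an idea of J.~Le Rousseau and E.~Zongo \cite[Proposition~4.2 and Section~5]{LZ}, introduced for plates with general boundary conditions. One conjugates by a weight whose gradient is normal to the boundary, with a Carleman parameter $\tau$ that dominates the spectral parameter $\sigma$. At tangential frequencies small compared with $\tau$, the traces are then estimated with no boundary condition at all. At the other frequencies $\sigma$ is negligible, and the \LS{} condition of the problem \emph{without weight and without parameter} suffices.

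Here $\sigma^2$ is the size of the time derivative of the weight. The argument on the roots of a homogeneous symbol used in \cite{LZ} is not available, because the interface symbol
\[
i\xi_0+|\xi'|^2\textstyle\sum_\pm k_\pm\big(|\xi'|^2+i\xi_0c_\pm/k_\pm\big)^{1/2}
\]
is not homogeneous for any scaling. We therefore use the \LS{} condition in the form of an a priori estimate without weight, and we separate the two frequency regimes by interpolation inequalities.

From the Carleman estimate we reach local controllability by known methods: propagation of smallness \cite{LR,FI}, an iteration in time as in \cite{Miller,PW}, and the source term method of \cite{LTT}. For the global result we prescribe the motion of the interface and move the required sources into $\omega$ by the Runge property of the heat equation (see \cite{Jones}). Runge approximation was used to control shapes in perfect fluids in \cite{GH}. To act on a phase that ends away from $\omega$, we let it grow a finger that reaches $\omega$, and we withdraw the finger quickly.

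\subsection{On Carleman estimates at an interface}

For parabolic equations with the usual transmission conditions, Carleman estimates were proven in \cite{DOP} under a monotonicity assumption on the coefficients, and in \cite{LRR} in general. As in \cite{LRR,LRL}, our weight is much steeper on the observed side. The interface condition we meet is of third order and contains a time derivative. It determines the flux on one side from the Cauchy data on the other only after an elliptic operator on the interface is inverted, and at the cost of a power of $\tau$.

\subsection{Geometrical setting}\label{sec:geo}

Let $\Gamma^*(t)$, $t\in[0,T]$, be a smooth family of interfaces, with phases $\Omega^*_\pm(t)$. Set $\Sigma=\Gamma^*(0)$, $D_\pm=\Omega_\pm^*(0)$ and $D=D_+\cup D_-$. In a thin \emph{collar} around $\Sigma$ we use the coordinates $x=y+r\nu$, with $y\in\Sigma$ and $|r|<r_0$. There is a smooth family of diffeomorphisms $\Phi_t$ of $\overline\Omega$, equal to the identity near $\pa\Omega$, such that
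\[
\Phi_t(D_\pm)=\Omega^*_\pm(t),\qquad \pa_t\Phi_t=V\nu\ \text{ on }\Sigma,\qquad \Phi_t(y,r)=\Phi_t(y)+r\nu(t,y).
\]
Indeed the last two conditions define $\Phi_t$ near $\Sigma$, and one integrates a cut-off of its velocity field. The Euclidean metric pulls back to a metric $g(t)$, equal to $dr^2+g'(t,r)$ in the collar. We set $\Lambda=1-\Delta_{g'(t,0)}$. The heat operators take the form
\begin{equation}\label{eq:P}
P_\pm=c_\pm\pa_t-k_\pm\Delta_g+X_\pm,
\end{equation}
where $X_\pm$ is a first-order differential operator in $x$ with smooth coefficients.

\subsection{Main results}

\subsubsection{Carleman estimate}
Let $P_\pm$ be of the form \eqref{eq:P}. Let $J_\pm-\Lambda$ be smooth functions on $[0,T]\times\Sigma$, and let $Z$ be a smooth family of differential operators of order at most two on $\Sigma$. If $p=(p_+,p_-)$ and both functions have the same trace $q$ on $\Sigma$, we set
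\begin{equation}\label{eq:T}
\cT p=\jump{kJ\pa_rp}-\pa_tq+Zq .
\end{equation}
With $\varphi(r)=(e^{\beta r}-1)/\beta$ we consider two weights in the collar:
\[
\text{(I)}\quad\phi_0=K\varphi(|r|),\qquad\qquad
\text{(II)}\quad\phi_0=\begin{cases}K\varphi(r)&\text{if }r\ge0,\\ \varphi(r)&\text{if }r\le0.\end{cases}
\]
The first one serves if all phases are observed, in particular in the one-phase case. The second one carries information from $D_+$ to $D_-$. Below, $\|\cdot\|$ and $|\cdot|$ are the $L^2$-norms on $(0,T)\times D$ and $(0,T)\times\Sigma$.

\begin{theorem}[Carleman estimate]\label{th:carleman}
Let $t_0\in(0,T)$. In case {\rm(II)} assume that $J_-(t_0)$ is injective. There exist positive constants $\beta,K,\kappa_0,\delta_0,C$ such that, with $\phi=b(t)+\tau\phi_0$,
\[
\tau^{1/2}\big(\|e^\phi p\|+|e^bq|\big)\le C\big(\|e^\phi Pp\|+|e^b\cT p|_{L^2(0,T;H^{-1}(\Sigma))}\big).
\]
This holds for $\sigma\ge1$, $\tau\ge\kappa_0\sigma$, all smooth $p_\pm$ with a common trace $q$ and supported in $\{|t-t_0|<\delta_0,\ |r|<r_0\}$, and all smooth $b$ such that
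\begin{equation}\label{eq:b}
|b'|\le\sigma^2\quad\text{and}\quad|b''|\le\sigma^3\quad\text{on the support of }p.
\end{equation}
\end{theorem}

\subsubsection{Controllability results}
A solution of \eqref{eq:stefan} is of class $C^N$ if the family $\Gamma(t)$ is $C^N$ and $\theta_\pm$ is $C^N$ in $(t,x)$ up to the boundary of its phase. A \emph{trajectory} is a $C^\infty$ solution with $f=0$. A \emph{state} is the value of $(\theta,\Gamma)$ at one time. Two states are close in $C^N$ if a diffeomorphism that is $C^N$-close to the identity matches their phases, and the temperatures are $C^N$-close in each phase after this identification. With a state we associate the selfadjoint elliptic operators on $\Gamma$
\begin{equation}\label{eq:J}
J_\pm=-\Delta_\Gamma-|\mathrm{II}|^2+\pa_\nu\theta_\pm,
\end{equation}
where $\mathrm{II}$ is the second fundamental form.

\begin{definition}
A state is \emph{nondegenerate} if one of the following holds:
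\begin{enumerate}
\item[(I)] every phase meets $\omega$;
\item[(II)] there are two phases, one of them misses $\omega$, and the operator \eqref{eq:J} of that phase is injective.
\end{enumerate}
\end{definition}

Exchanging the phases and changing the signs of $\theta$, $\theta_b$ and $f$ preserves \eqref{eq:stefan}. Hence, if a phase misses $\omega$, we may assume that it is $\Omega_-$.

\begin{theorem}[local exact controllability]\label{th:local}
Let $(\theta^*,\Gamma^*)$ be a trajectory on $[0,T]$ that is nondegenerate at some time $t_0\in(0,T)$. For every $N\ge2$ there exists $N_1\ge N$ with the following property. Consider a $C^{N_1}$ solution with $f=0$ on a time interval with endpoint $0$, whose state at $t=0$ is sufficiently close to $(\theta^*,\Gamma^*)(0)$ in $C^{N_1}$. Then there exist $f\in C^N_c((0,T)\times\omega)$ and a $C^N$ solution of \eqref{eq:stefan} on $[0,T]$ that agrees with it to order $N$ at $t=0$ and equals $(\theta^*,\Gamma^*)$ near $t=T$. The control tends to $0$ in $C^N$ with the distance between the two initial states.
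\end{theorem}

Two interfaces are \emph{isotopic} if they are joined by a smooth family of interfaces in $\Omega$ that respects the labels of the phases. In the one-phase case we also require that $\Omega_+$ meet $\omega$ all along this family.

\begin{theorem}[global controllability in any time]\label{th:global}
Let $T>0$ and $N\ge2$. Let $(\theta^0,\Gamma^0)$ be a trajectory defined for small $t\ge0$, and let $(\theta^1,\Gamma^1)$ be a trajectory defined for $t\le T$ close to $T$. Assume that $\Gamma^0(0)$ and $\Gamma^1(T)$ are isotopic.
\begin{enumerate}
\item There are $C^N$ solutions of \eqref{eq:stefan} on $[0,T]$, with controls in $C_c^\infty((0,T)\times\omega)$, that equal $(\theta^0,\Gamma^0)$ near $t=0$ and whose final states converge to $(\theta^1,\Gamma^1)(T)$ in $C^N$.
\item If $(\theta^1,\Gamma^1)(T)$ is nondegenerate, there is a $C^N$ solution of \eqref{eq:stefan} on $[0,T]$, with $f\in C_c^N((0,T)\times\omega)$, that equals $(\theta^0,\Gamma^0)$ near $t=0$ and $(\theta^1,\Gamma^1)$ near $t=T$.
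\end{enumerate}
\end{theorem}

In the two-phase case the isotopy assumption is necessary for classical solutions. In the one-phase case it implies nondegeneracy. For instance, consider the strip of \cite{GM}, in any dimension. Every trajectory whose interface is a graph above $\omega$, however large, is brought exactly to the flat equilibrium in any time.

\subsection{Some open questions}

\subsubsection{Degenerate targets}
We do not know whether the second part of Theorem~\ref{th:global} holds for degenerate two-phase targets. Linearization cannot decide this. If the target is a ball $\Omega_-$ at equilibrium and $\omega\subset\Omega_+$, then $\ker J_-$ is the space of spherical harmonics of degree one. By \eqref{eq:lin} below, the corresponding components of the linearized temperature in the ball solve a homogeneous Dirichlet problem, on which the control has no effect.

\subsubsection{Vanishing surface tension}
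Our estimates use the curvature term throughout. They give no information on the classical Stefan problem or on the cost of the control as the surface tension goes to zero.

\subsection{Outline}

Section~\ref{sec:spaces} gathers properties of parabolic Sobolev spaces. Section~\ref{sec:lin} introduces the linearized problem, its adjoint, and the estimate without weight. Section~\ref{sec:oneside} gives an estimate on one side of the interface, and Theorem~\ref{th:carleman} is proven in Section~\ref{sec:carleman}. We deduce an observability inequality in Section~\ref{sec:obs}, Theorem~\ref{th:local} in Section~\ref{sec:local}, and Theorem~\ref{th:global} in Section~\ref{sec:global}. Two proofs of a classical nature are in the appendix.

\subsection{Some notation}

All functions are real valued. We drop the subscript $\pm$ in statements that hold in each phase. The $L^2$ inner products on $(0,T)\times D$ and $(0,T)\times\Sigma$, for the measures given by $g(t)$, are $(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$. The norm $\|\cdot\|_\pm$ is $\|\cdot\|$ restricted to $D_\pm$. We write $L^2H^s$ for $L^2(0,T;H^s)$. Arguments based on the Fourier transform in $t$ or on slices $\{r=\text{const}\}$ use a fixed product measure, which gives equivalent norms. Finally, $a\lesssim a'$ means $a\le Ca'$.

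\section{Parabolic Sobolev spaces: notation and some properties}\label{sec:spaces}

For $X=D_\pm$ or $\Sigma$, and $s\ge0$, set
\[
\widetilde\cH^s(X)=L^2(0,T;H^s(X))\cap H^{s/2}(0,T;L^2(X)).
\]
Let $\cH^s(X)$ be the space of functions whose extension by zero has this regularity on $(-\infty,T)$. Its norm is $\|\cdot\|_s$ on $D$ and $|\cdot|_s$ on $\Sigma$. If $s$ is not an odd integer, $\cH^s$ is the closed subspace of $\widetilde\cH^s$ defined by the vanishing of the traces at $t=0$. We use the following standard facts; see \cite[Chapter~4]{LM}, and \cite{Yamazaki} for the last one.

\begin{enumerate}
\item A space derivative lowers $s$ by one and $\pa_t$ lowers it by two. A smooth family of pseudo-differential operators of order $0$ on $\Sigma$ is bounded on these spaces.
\item The trace map $w\mapsto(w,\pa_rw)_{|\Sigma}$ is bounded from $\cH^{s+2}(D_\pm)$ to $\cH^{s+3/2}\times\cH^{s+1/2}$. For $s=0$ it has a bounded right inverse, with values supported in the collar, that preserves vanishing before any given time.
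\item For $\tau\ge1$ and $\eps>0$,
\begin{equation}\label{eq:interp}
\tau\|\nabla w\|+\tau^{3/2}|w|+\tau|w|_{1/2}+\tau^{1/2}|\pa_rw|\le\eps\|w\|_2+C_\eps\tau^2\|w\|.
\end{equation}
\item If $s>2N+d+2$, with $N\ge0$, then $\widetilde\cH^s$ is an algebra embedded in $C^N$. For a smooth function $\Xi$, the map $w\mapsto\Xi(t,x,w)$ is then smooth on $\widetilde\cH^s$. Each of its differentials is locally bounded in terms of finitely many derivatives of $\Xi$.
\end{enumerate}

For an even integer $s\ge0$ we define
\begin{align*}
\E^s&=\{(u,h);\ u\in\cH^{s+2}(D),\ u_{|\pa\Omega}=0,\ \Lambda h\in\cH^{s+3/2}(\Sigma),\ \pa_th\in\cH^{s+1/2}(\Sigma)\},\\
\F^s&=\{(F,G_\pm,G);\ F\in\cH^s(D),\ G_\pm\in\cH^{s+3/2}(\Sigma),\ G\in\cH^{s+1/2}(\Sigma)\}.
\end{align*}
The spaces $\widetilde\E^s$ and $\widetilde\F^s$ are defined likewise. We identify a function $f$ on $(0,T)\times D$ with $(f,0,0)$.

\section{The linearized problem and its adjoint}\label{sec:lin}

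\subsection{Formulation in a fixed domain}\label{sec:F}

Let $(\theta^*,\Gamma^*)$ be a smooth solution of \eqref{eq:stefan} with a source $f^*\in C^\infty([0,T]\times\overline\Omega)$, not necessarily supported in $\omega$. Extend $\theta^*_\pm$ smoothly to $[0,T]\times\overline\Omega$. Let $\zeta_0\in C_c^\infty(-r_0,r_0)$ equal $1$ near $0$. Following \cite{Hanzawa}, we describe nearby pairs by $z=(u,h)$, where
\[
\Psi_h=\Phi_t+\zeta_0(r)h(t,y)\nu(t,y),\qquad\Gamma(t)=\Psi_h(\Sigma),\qquad\theta_\pm=\theta^*_\pm+u_\pm\circ\Psi_h^{-1}.
\]
Set
\[
\cF(z)=\big(c\pa_t\theta-k\Delta\theta-f^*,\ \theta_\pm+H,\ V+\jump{k\pa_\nu\theta}\big)\circ\Psi_h .
\]
Then $\cF(0)=0$. The three components are smooth functions of $(t,x)$ and of, respectively,
\[
(\nabla u,\nabla^2u,\pa_tu,h,\nabla h,\nabla^2h,\pa_th),\qquad(u,h,\nabla h,\nabla^2h),\qquad(\nabla u,h,\nabla h,\pa_th).
\]
For even $s>d+2$, the map $\cF$ is thus smooth from a neighborhood of $0$ in $\widetilde\E^s$ to $\widetilde\F^s$. It is local in time, and $\cF(z_0+z)-\cF(z_0)\in\F^s$ if $z\in\E^s$.

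Under a normal displacement $h$, the first variations of $H$, $V$ and $\nu$ are $-\Delta_\Gamma h-|\mathrm{II}|^2h$, $\pa_th$ and $-\nabla_\Gamma h$. The function $c\pa_t\theta^*-k\Delta\theta^*-f^*$ vanishes with its gradient on the closure of each phase. Hence $L=d\cF(0)$ is given by
\begin{equation}\label{eq:lin}
L(u,h)=\big(Pu,\ u_\pm+J_\pm h,\ \pa_th+\jump{k\pa_ru}+Z_1h\big).
\end{equation}
Here $J_\pm$ is the operator \eqref{eq:J} of $(\theta^*,\Gamma^*)(t)$, and $Z_1h=\jump{k\pa_\nu^2\theta^*}h-\jump{k\nabla_\Gamma\theta^*}\cdot\nabla_\Gamma h$.

\subsection{The adjoint system}

Let ${}^t\!P$ be the pull-back of $-c\pa_t-k\Delta$. Let $p_\pm$ be smooth, with a common trace $q$ on $\Sigma$, and vanish on $\pa\Omega$ and near $t=T$. For $(u,h)\in\E^0$, the Green formula in the moving phases gives
\[
(Pu,p)-(u,{}^t\!Pp)=\langle\jump{k\pa_ru},q\rangle-\iint_\Sigma\jump{u\,(k\pa_rp-cVq)} .
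\]
If $L(u,h)=(F,0,G)$, this becomes
\begin{equation}\label{eq:green}
(F,p)-\langle G,q\rangle=(u,{}^t\!Pp)+\langle h,\mathcal Sp\rangle,
\end{equation}
with $\mathcal Sp=\jump{J(k\pa_rp-cVq)}-{}^t(\pa_t+Z_1)q$. The adjoint system is ${}^t\!Pp=0$, $\mathcal Sp=0$. After a reversal of time it reads
\begin{equation}\label{eq:adj}
Pp=0\ \text{ in }D,\qquad p_\pm=q\ \text{ and }\ \cT p=0\ \text{ on }\Sigma,\qquad p=0\ \text{ on }\pa\Omega,
\end{equation}
for some operators $P$ and $\cT$ of the forms \eqref{eq:P} and \eqref{eq:T}.

For any operator of the form \eqref{eq:T}, setting $m=-\Lambda^{-1}q$ gives
\begin{equation}\label{eq:m}
p_\pm+\Lambda m=0,\qquad\Lambda^{-1}\cT p=\pa_tm+\jump{B\pa_rp}+Rm,\qquad B_\pm=k_\pm\Lambda^{-1}J_\pm .
\end{equation}
The operators $B_\pm-k_\pm$ and $R$ are smooth families of pseudo-differential operators on $\Sigma$, of orders $-2$ and $2$.

\subsection{The estimate without weight}

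Both \eqref{eq:lin} and \eqref{eq:adj}--\eqref{eq:m} are of the form
\[
\mathcal L(u,h)=\big(Pu,\ u_\pm+(\Lambda+j_\pm)h,\ \pa_th+\jump{B\pa_ru}+Rh\big),
\]
with smooth functions $j_\pm$, and with $B_\pm-k_\pm$ and $R$ of orders $-2$ and $2$. The next proposition plays the part of the \LS{} condition. Results of this type are known \cite{EPS,PS}; we prove the version we need in Appendix~\ref{app:wp}.

\begin{proposition}\label{prop:wp}
For every even $s\ge0$, the map $\mathcal L:\E^s\to\F^s$ is an isomorphism. If $\mathcal Lz$ vanishes before some time, so does $z$. Moreover, if $\mathcal L(u,h)=(F,0,G_1+G_2)$, then
\begin{equation}\label{eq:wp}
\|u\|_2\lesssim\|F\|+|G_1|_{1/2}+|G_2|_{L^2H^1}.
\end{equation}
This estimate holds uniformly on the intervals $(0,T')$ with $T'\le T$.
\end{proposition}

\section{An estimate on one side of the interface}\label{sec:oneside}

Let $\mathcal D$ be a compact manifold with boundary, of any dimension, with a smooth family of metrics $g(t)$ and outward unit normal $\n$. Let $P=c\pa_t-k\Delta_g+X$ be as in \eqref{eq:P} and set $a=c/k$. Let $\psi\in C^\infty(\mathcal D)$ be locally constant on $\pa\mathcal D$, with $d\psi\ne0$ on a compact set $\mathcal K$. Set $\varphi=(e^{\beta\psi}-1)/\beta$.

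\begin{lemma}\label{lem:basic}
For every sufficiently large $\beta$ there exist $C>0$ and a smooth function $\varkappa$ such that the following holds. Let $p$ be smooth with compact support in $(0,T)\times\mathcal K$, let $b$ satisfy \eqref{eq:b} with $\sigma\ge1$, and let $\mu\ge C\sigma$. Then $v=e^{\mu\varphi}p$ satisfies
\[
C^{-1}\big(\|\cA v\|^2+\mu^3\|v\|^2+\mu\|\nabla v\|^2\big)+\cB(v)\le C\|e^{\mu\varphi}(P-cb')p\|^2,
\]
where $\cA v=a\pa_tv+2\mu\nabla\varphi\cdot\nabla v$ and
\begin{align*}
\cB(v)={}&-\mu\iint_{\pa\mathcal D}\pa_\n\varphi\,\Big((\pa_\n v)^2+\big(\mu^2(\pa_\n\varphi)^2+ab'\big)v^2-|\nabla'v|^2\Big)\\
&-\iint_{\pa\mathcal D}\pa_\n v\,(a\pa_tv+\mu\varkappa v).
\end{align*}
Here $\nabla'$ is the tangential gradient.
\end{lemma}

This is the usual parabolic computation \cite{FI}, with all boundary terms kept. It is carried out in Appendix~\ref{app:basic}.

In a half collar, with $\psi=\pm r$, the term $\|\cA v\|$ controls $v$ on each slice. Let $\ell_v(r)$ be the $L^2$-norm of $v$ in $(t,y)$ at fixed $r$. Since $\iint v\,\pa_tv=0$, the integral of $v\cA v$ on a slice equals $2\mu(\pa_r\varphi)\ell_v\ell_v'$. Hence $|\ell_v'|\lesssim\mu^{-1}\ell_{\cA v}$ almost everywhere, and
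\begin{equation}\label{eq:slice}
\ell_v(r)\lesssim\ell_v(0)+\mu^{-1}|r|^{1/2}\|\cA v\|.
\end{equation}

\section{Local Carleman estimate across the interface}\label{sec:carleman}

In this section we prove Theorem~\ref{th:carleman}. We fix $\beta$ so that Lemma~\ref{lem:basic} applies in both half collars with $\psi=\pm r$, and to $c_+\pa_t-k_+\pa_r^2$ on $[0,r_0]$ with $\psi=r$. We set $\lambda=K\tau$ with $K\ge1$. We always assume that $\kappa_0$ is large and $\delta_0$ is small. \emph{Implicit constants do not depend on $K$, $\kappa_0$, $\delta_0$, $\tau$, $\sigma$, $b$ or $p$.}

We rename $e^bp$ as $p$, and we set $m=-\Lambda^{-1}q$ and $n_\pm=\pa_rp_{\pm|\Sigma}$. By \eqref{eq:m},
\begin{equation}\label{eq:conj}
(P-cb')p=F,\qquad(\pa_t-b')m+\jump{Bn}+Rm=G,
\end{equation}
and the right-hand side in Theorem~\ref{th:carleman} is equivalent to
\[
\sF=\|e^{\tau\phi_0}F\|+|G|_{L^2H^1}.
\]
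We use two conjugated functions, and a norm for the second one:
\[
v=e^{\tau\phi_0}p,\qquad w=e^{-2\tau|r|}p,\qquad M=\|w\|_2+\tau^2\|w\|+\tau^{5/2}|m|.
\]
Since $\varphi(r)\ge r$, we have pointwise
\begin{equation}\label{eq:wv}
|w|\le e^{-\lambda r}|v|\ \text{ for }r>0,\qquad|w|\le e^{-\tau|r|}|v|\ \text{ for }r<0.
\end{equation}
On $\Sigma$ we have $w=q$ and $n_\pm=\pa_rw_\pm\pm2\tau q$. The trace theorem and \eqref{eq:interp} give
\begin{equation}\label{eq:traces}
|q|_{3/2}+\tau^{3/2}|q|+|n_\pm|_{1/2}+\tau^{1/2}|n_\pm|\lesssim M.
\end{equation}
By the duality of $H^{1/4}$ and $H^{-1/4}$ in time, and by interpolation on $\Sigma$, it follows that for all $\mu\ge1$ and $\eps>0$
\begin{equation}\label{eq:bad}
|\langle n_\pm,\pa_tq\rangle|\lesssim M^2,\qquad\mu|\nabla'q|^2\le\eps\mu^3|q|^2+C_\eps M^2.
\end{equation}
An integration by parts also gives $|\langle q,\pa_tq\rangle|\lesssim|q|^2$.

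\subsection{Estimate of the high tangential frequencies}

\begin{lemma}\label{lem:high}
We have $M\lesssim\sF+\tau^2\|w\|+\tau^{5/2}|m|$.
\end{lemma}

\begin{proof}
As $|b'|\le\tau^2$ and $-2|r|\le\phi_0$, we have $\|Pw\|\lesssim\sF+\tau\|\nabla w\|+\tau^2\|w\|$. On $\Sigma$ we have $w_\pm+\Lambda m=0$ and
\[
\pa_tm+\jump{B\pa_rw}+Rm=-2\tau(B_++B_-)q+(G+b'm).
\]
We apply \eqref{eq:wp}, with these two terms as $G_1$ and $G_2$:
\[
\|w\|_2\lesssim\sF+\tau\|\nabla w\|+\tau^2\|w\|+\tau|q|_{1/2}+\tau^2|m|_{L^2H^1}.
\]
Moreover $\tau^2|m|_{L^2H^1}\lesssim\tau^2|m|^{1/2}|q|^{1/2}\lesssim\tau^{5/2}|m|+\tau^{3/2}|q|$. We conclude with \eqref{eq:interp}.
\end{proof}

It remains to bound the last two terms in Lemma~\ref{lem:high} by a multiple of $\lambda\sF$ plus a small multiple of $M$.

\subsection{The side where the weight increases}

\begin{lemma}\label{lem:plus}
We have
\begin{gather}
\lambda^{3/2}\|v\|_++\lambda^{3/2}|q|+\lambda^{1/2}|n_+|+\lambda^2\|w\|_+\lesssim\sF+M,\label{eq:plus}\\
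\lambda^{5/2}|m|+\lambda^{1/2}|\pa_tm|\lesssim\lambda\sF+M.\label{eq:mest}
\end{gather}
In case {\rm(I)}, estimate \eqref{eq:plus} also holds with the subscript $-$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:basic} in $\{r\ge0\}$ with $\psi=r$ and $\mu=\lambda$. On $\Sigma$ we have $\pa_\n\varphi=-1$ and $\pa_rv=n_++\lambda q$. Thus \eqref{eq:bad} gives
\[
\cB(v)\ge\tfrac12\big(\lambda|\pa_rv|^2+\lambda^3|q|^2\big)-CM^2.
\]
This bounds $\|\cA v\|_+$ and the first three terms of \eqref{eq:plus} by $C(\sF+M)$. Then \eqref{eq:slice} and \eqref{eq:wv} give
\[
\|w\|_+^2\lesssim(\sF+M)^2\int_0^\infty e^{-2\lambda r}\lambda^{-3}(1+\lambda r)\,dr\lesssim\lambda^{-4}(\sF+M)^2.
\]
This proves \eqref{eq:plus}. In case (I) the same proof applies in $\{r\le0\}$ with $\psi=-r$.

To prove \eqref{eq:mest}, set $\tilde p=-\Lambda^{-1}p_+$, where $\Lambda^{-1}$ acts in $y$ for each $(t,r)$. Its trace is $m$. We apply $\Lambda^{-1}$ to the first equation of \eqref{eq:conj}. The operator $\Lambda^{-1}Q$ is bounded on $L^2(\Sigma)$ if $Q$ is tangential of order two, and so is $\Lambda^{-1}\alpha\Lambda$ if $\alpha$ is a smooth function. Hence, with $\tilde v=e^{\lambda\varphi}\tilde p$,
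\[
\big\|e^{\lambda\varphi}\big(c_+(\pa_t-b')-k_+\pa_r^2\big)\tilde p\big\|_+\lesssim\sF+\|v\|_++\|\pa_r\tilde v\|_++\lambda\|\tilde v\|_+.
\]
We apply Lemma~\ref{lem:basic} on $[0,r_0]$ for each $y$ and integrate in $y$. The last two terms above are absorbed. There is now no tangential gradient in the boundary form, which is bounded below by $C^{-1}\lambda^3|m|^2-C\lambda^{-1}|\pa_tm|^2$. Together with \eqref{eq:plus}, this yields
\begin{equation}\label{eq:m1}
\lambda^{5/2}|m|\lesssim\lambda\sF+\lambda\|v\|_++\lambda^{1/2}|\pa_tm|\lesssim\lambda\sF+M+\lambda^{1/2}|\pa_tm|.
\end{equation}
By \eqref{eq:conj}, $\pa_tm=b'm+G-(\jump{Bn}+Rm)$. Since $R\Lambda^{-1}$ is of order $0$, \eqref{eq:traces} gives $|\jump{Bn}+Rm|_{1/2}\lesssim M$. We use this expression for time frequencies larger than $\eps\lambda^2$, and we bound $\pa_t$ by $\eps\lambda^2$ for the others. We find
\[
|\pa_tm|\lesssim(\eps\lambda^2+\sigma^2)|m|+\sF+\eps^{-1/4}\lambda^{-1/2}M.
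\]
As $\sigma\le\lambda/\kappa_0$, this and \eqref{eq:m1} give \eqref{eq:mest} for a fixed small $\eps$.
\end{proof}

\subsection{The side where the weight decreases}

\begin{lemma}\label{lem:minus}
In case {\rm(II)} we have $\tau^{3/2}\|v\|_-\lesssim\sF+M$. Moreover, for every $\eps>0$ there exists $C_\eps$ such that
\[
\tau^2\|w\|_-\le\eps M+C_\eps\big(K^{-1/2}+\delta_0+\kappa_0^{-1}\big)M+C_\eps\lambda\sF .
\]
\end{lemma}

\begin{proof}
\emph{The Cauchy data.} The operator $J_-(t_0)$ is selfadjoint, elliptic and injective. Hence $B_-(t)$ has a uniformly bounded inverse on $L^2(\Sigma)$ for $t$ near $t_0$. By \eqref{eq:conj},
\[
|n_-|\lesssim|n_+|+|q|+|\pa_tm|+\sigma^2|m|+\sF .
\]
Lemma~\ref{lem:plus} then gives
\begin{equation}\label{eq:cauchy}
\tau^{3/2}|q|+\tau^{1/2}|n_-|\lesssim K^{-1/2}(\lambda\sF+M).
\end{equation}

\emph{Away from the interface.} We apply Lemma~\ref{lem:basic} in $\{r\le0\}$ with $\psi=r$ and $\mu=\tau$. By \eqref{eq:traces} and \eqref{eq:bad} we have $|\cB(v)|\lesssim M^2$. Thus
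\[
\|\cA v\|_-+\tau^{3/2}\|v\|_-\lesssim\sF+M,
\]
which contains the first claim. For $\ell\ge1$, \eqref{eq:slice} and \eqref{eq:wv} give
\begin{equation}\label{eq:tail}
\tau^4\|w\|^2_{L^2(r<-\ell/\tau)}\lesssim(\sF+M)^2\int_\ell^\infty e^{-2\rho}(1+\rho)\,d\rho\lesssim e^{-\ell}(\sF+M)^2.
\end{equation}

\emph{Near the interface.} Let $\|\cdot\|_U$ be the $L^2$-norm on the layer $U=\{-\ell/\tau<r<0\}$. There all the exponential weights are comparable to $1$, with constants depending on $\ell$. Hence
\[
\|\pa_tp\|_U+\|\nabla^2p\|_U+\tau\|\nabla p\|_U+\tau^2\|p\|_U\le C_\ell M.
\]
Let $\Delta_0=\Delta_{g'(t_0,0)}$ and $a=c_-/k_-$. Freezing the coefficients in \eqref{eq:conj} gives
\[
\pa_r^2p=(a\pa_t-\Delta_0)p+F_1,\qquad\|F_1\|_U\le C_\ell\big(\sF+(\delta_0+\tau^{-1}+\sigma^2\tau^{-2})M\big).
\]
For $\varrho\ge1$, let $\Pi$ be the spectral projector of $|\pa_t|-\Delta_0$ on $L^2(\R\times\Sigma)$ for the interval $[0,\varrho^2\tau^2]$. It commutes with $\pa_r$, $\pa_t$ and $\Delta_0$. On the one hand,
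\[
\tau^2\|(1-\Pi)p\|_U\le\varrho^{-2}\|(|\pa_t|-\Delta_0)p\|_U\le C_\ell\varrho^{-2}M.
\]
On the other hand, $\Pi p$ solves a second-order differential equation in $r$, on an interval of length $\ell/\tau$, whose coefficient has norm $O(\varrho^2\tau^2)$. The Gronwall lemma gives
\[
\tau^2\|\Pi p\|_U\le C_{\ell,\varrho}\big(\tau^{3/2}|q|+\tau^{1/2}|n_-|+\|F_1\|_U\big).
\]
We have $\|w\|_U\le\|p\|_U$ and $\tau^{-1}+\sigma^2\tau^{-2}\le2\kappa_0^{-1}$. The result follows from these estimates, \eqref{eq:cauchy} and \eqref{eq:tail}, by choosing first $\ell$ and then $\varrho$ large in terms of $\eps$.
\end{proof}

\subsection{Final estimate}

\begin{proof}[Proof of Theorem~\ref{th:carleman}]
By Lemmata~\ref{lem:high} and~\ref{lem:plus},
\[
M\lesssim\lambda\sF+K^{-2}M+\tau^2\|w\|_- .
\]
In case (I) the last term is absent or is $O(K^{-2}(\sF+M))$, and we choose $K$ large. In case (II) we use Lemma~\ref{lem:minus}. We first choose $\eps$ small, and then $K$, $\delta_0^{-1}$ and $\kappa_0$ large. With these parameters fixed, we obtain $M\le C\tau\sF$ in both cases. Lemmata~\ref{lem:plus} and~\ref{lem:minus} now give
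\[
\tau^{3/2}(\|v\|+|q|)\le C(\sF+M)\le C\tau\sF.\qedhere
\]
\end{proof}

\section{Global estimate and observability}\label{sec:obs}

We consider the adjoint system along a trajectory that is nondegenerate at time $t_0$, with time reversed about $t_0$. In case (I), let $\omega_0\Subset\omega_1$ consist of two concentric balls in each phase $D_\pm$. In case (II), we take such balls in $D_+$ only. We choose them, and we decrease $\delta_0\le1/2$ and $r_0$, so that $\overline\omega_1\subset D$ misses the collar and $\Phi_t(\overline\omega_1)\subset\omega$ for $t\in I_0=(t_0-\delta_0,t_0+\delta_0)\Subset(0,T)$.

\subsection{A global interpolation inequality}

For a compact interval $I\subset I_0$ and a smooth solution $p$ of \eqref{eq:adj} on $I$, set
\[
O(I)=\|p\|_{L^2(I\times\omega_0)},\qquad\cN(I)=\|p\|_{L^2(I;H^2(D))}.
\]
Let $\gamma I$ be the interval with the same center and with length $\gamma|I|$. We say that an open set $U\subset\Omega$ is \emph{observed} if there exist $\gamma,\vartheta\in(0,1)$ and $C>0$ such that, for all such $I$ and $p$,
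\begin{equation}\label{eq:observed}
\|p\|_{L^2(\gamma I\times U)}\le e^{C/|I|}O(I)^\vartheta\cN(I)^{1-\vartheta}.
\end{equation}
The set $\omega_0$ is observed, and so is a finite union of observed sets. By interpolation with $\cN(I)$, a bound of the same form then holds in $L^2(\gamma I;H^1(U'))$ for every $U'\Subset U\cap D$.

\begin{lemma}\label{lem:observed}
The set $\Omega$ is observed.
\end{lemma}

\begin{proof}
\emph{Step 1: use of a Carleman estimate.} Let $\zeta(x)$ be a cut-off function, constant near $\Sigma$. Assume that Theorem~\ref{th:carleman}, or Lemma~\ref{lem:basic} with $\cB\ge0$, applies to the functions $\chi(t)\zeta p$ with a weight $b+\tau\phi_1(x)$. Assume also that
\[
\supp\nabla\zeta\subset U'\cup\{\phi_1\le\alpha\},
\]
where $U'\Subset U\cap D$ and $U$ satisfies \eqref{eq:observed}. We claim that, for $\eps>0$, every open set $U_1$ on which $\zeta=1$ and $\phi_1\ge\alpha+3\eps$ is observed.

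Let $I'=\gamma I$ have center $t'$ and length $\delta$. Take $\chi$ supported in the interior of $I'$, equal to $1$ on $\frac12I'$, with $|\chi'|\lesssim\delta^{-1}$. Take $b=-\tau A(t-t')^2/\delta^2$, with $A>0$ and $A\ge16(\max\phi_1-\alpha)$. If $\tau\ge C/\delta$ with $C$ large, then \eqref{eq:b} holds with $\sigma=\tau/\kappa_0$. The terms containing $\chi'$, including $\cT(\chi\zeta p)=-\chi'\zeta q$, are supported where $b+\tau\phi_1\le\tau\alpha$. The same is true of the terms containing derivatives of $\zeta$, outside $U'$. Finally $b\ge-\eps\tau$ on $\gamma'I'$ for a small fixed $\gamma'$. Hence
\[
\|p\|_{L^2(\gamma'I'\times U_1)}\lesssim e^{C\tau}\|p\|_{L^2(I';H^1(U'))}+e^{-\eps\tau}\cN(I),\qquad\tau\ge C/\delta.
\]
Optimizing in $\tau$ proves the claim.

\emph{Step 2: inside a phase.} Assume that $D_\pm$ contains an observed ball. Take a Morse function $\psi$ on $\overline D_\pm$ that vanishes on $\Sigma$ with nonzero gradient, is positive elsewhere, and satisfies $\psi=1$ and $\pa_\n\psi<0$ on $\pa\Omega\cap\overline D_\pm$. Since $D_\pm$ is connected, we can move its critical points into the ball by a compactly supported diffeomorphism, as in \cite{FI}. Let $\zeta$ vanish near these points and near $\Sigma$, with $\supp\nabla\zeta$ contained in the ball and in an arbitrarily thin layer along $\Sigma$. In Lemma~\ref{lem:basic} we have $\cB\ge0$, because $p=0$ on $\pa\Omega$. By Step~1, the set $D_\pm\setminus\{|r|\le\eta\}$ is observed for every small $\eta>0$.

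\emph{Step 3: across the interface.} We use Theorem~\ref{th:carleman}, with $\zeta\in C_c^\infty(-r_0,r_0)$ equal to $1$ for $|r|\le r_0/2$. In case (I), Step~2 applies in every phase, so $\supp\nabla\zeta$ lies in an observed set and we take $\alpha=-1$. In case (II), Step~2 applies in $D_+$ and we take $\alpha=\varphi(-r_0/2)$. In both cases Step~1 shows that $\{|r|<r_0/4\}$ is observed. This set contains a ball in each phase, and Step~2 concludes the proof.
\end{proof}

\subsection{Observability inequality}

\begin{theorem}[observability inequality]\label{th:obs}
There exists $C>0$ such that every smooth solution of \eqref{eq:adj} on an interval $I=[t_1,t_1+\delta]\subset I_0$ satisfies
\[
\cN([t_1+\delta/2,t_1+\delta])\le e^{C/\delta}O(I).
\]
\end{theorem}

\begin{proof}
Set $\mathcal E(t)=\cN([t,t_1+\delta])$. Let $I'=[t',t'']\subset I$, and let $\chi$ increase from $0$ to $1$ within $\gamma I'$, with $\gamma$ given by Lemma~\ref{lem:observed}. The pair $\chi(p,m)$ has data $(c\chi'p,0,\chi'm)$, and $\|m\|_{H^1(\Sigma)}\lesssim\|p\|_{H^1(D)}$ at each time. By \eqref{eq:wp}, interpolation, and Lemma~\ref{lem:observed},
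\[
\mathcal E(t'')\lesssim|I'|^{-1}\|p\|_{L^2(\gamma I';H^1(D))}\le e^{C/|I'|}O(I)^\vartheta\mathcal E(t')^{1-\vartheta}
\]
for some $\vartheta\in(0,1)$. We apply this between the consecutive times $t_1+\delta/(2j)$, $j\ge1$. After $i$ steps we obtain
\[
\mathcal E(t_1+\delta/2)\le\exp\Big(\frac C\delta\sum_{j\ge1}j^2(1-\vartheta)^{j-1}\Big)\,O(I)^{1-(1-\vartheta)^i}\,\mathcal E(t_1)^{(1-\vartheta)^i}.
\]
We let $i\to\infty$.
\end{proof}

\section{Local exact controllability}\label{sec:local}

We keep the sets $\omega_0$, $\omega_1$, $I_0$ of Section~\ref{sec:obs} and return to the original direction of time.

\subsection{Control of the linearized problem}

\begin{proposition}\label{prop:lincontrol}
Let $s\ge0$ be even. There exists $C>0$ such that the following holds for all $[t_1,t_2]\subset I_0$, with $\delta=t_2-t_1$. With each $\sg\in\F^s$ that vanishes for $t>t_1$ one can associate linearly $z\in\E^s$, vanishing for $t>t_2$, and $f\in\cH^s$, supported in $[t_1,t_2]\times\overline\omega_1$, such that
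\[
Lz=\sg+f,\qquad\|z\|_{\E^s}+\|f\|_s\le e^{C/\delta}\|\sg\|_{\F^s}.
\]
\end{proposition}

\begin{proof}
Let $\hat z=(\hat u,\hat h)=L^{-1}\sg$. Let $\chi$ decrease from $1$ to $0$ within $(t_1,t_1+\delta/2)$, with $|\chi^{(j)}|\le C_j\delta^{-j}$. Then
\[
L(\chi\hat z)=\sg+\sg',\qquad\sg'=(F',0,G')=(c\chi'\hat u,0,\chi'\hat h).
\]
By Theorem~\ref{th:obs}, every smooth solution of the adjoint system on $[t_1,t_2]$ satisfies
\[
|(F',p)-\langle G',q\rangle|\le e^{C/\delta}\|\sg\|_{\F^s}\|p\|_{L^2((t_1,t_2)\times\omega_0)}.
\]
We apply the Riesz theorem in the closure of the restrictions of these solutions to $(t_1,t_2)\times\omega_0$. It gives $f_0\in L^2((t_1,t_2)\times\omega_0)$, linear in $\sg$, with $\|f_0\|\le e^{C/\delta}\|\sg\|_{\F^s}$ and $(f_0,p)=(F',p)-\langle G',q\rangle$ for all such $p$.

Set $z'=(u',h')=L^{-1}(f_0-\sg')\in\E^0$. It vanishes for $t<t_1$. Take smooth $F''$ and $G''$ with compact support in $\{t_2<t<T\}$. By \eqref{eq:m} and Proposition~\ref{prop:wp}, used for all $s$, there is a smooth $p$ as in \eqref{eq:green} with ${}^t\!Pp=F''$ and $\mathcal Sp=G''$. Then \eqref{eq:green} gives $(u',F'')+\langle h',G''\rangle=0$. Hence $z'=0$ for $t>t_2$.

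We regularize the control by a cut-off, as in \cite{BGP}. Let $\zeta\in C_c^\infty(\omega_1)$ equal $1$ near $\overline\omega_0$, and set
\[
z=\chi\hat z+\big((1-\zeta)u',h'\big),\qquad f=\zeta F'-[P,\zeta]u'.
\]
Then $Lz=\sg+f$. Near $\supp\nabla\zeta$ we have $Pu'=-F'$, so interior parabolic regularity gives
\[
\|f\|_s\lesssim\|F'\|_s+\|u'\|\le e^{C/\delta}\|\sg\|_{\F^s}.
\]
The bound on $z$ follows from Proposition~\ref{prop:wp}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:local}}

Fix an even $s>2N+d+2$ and set $N_1=3s+4$. We write the given solution as $\check z$ in the coordinates of Section~\ref{sec:F}, and we let $\eps$ be the $C^{N_1}$-norm of $\check z(0)$. The third and first components of the equation $\cF(\check z)=0$ express $\pa_t\check z$ in terms of space derivatives of order at most two. Hence $\pa_t^j\check z(0)=O(\eps)$ in $C^{N_1-2j}$ for $j\le s$.

Let $z_0$ be the Taylor polynomial of $\check z$ in $t$ of degree $s$, multiplied by a fixed cut-off that equals $1$ near $0$ and is supported in $\{t<t_0\}$. Then $z_0=O(\eps)$ in $\widetilde\E^s$. The time derivatives of $\cF(z_0)$ of order less than $s$ vanish at $t=0$, so $\cF(z_0)=O(\eps)$ in $\F^s$. We look for $z\in\E^s$ with $\cF(z_0+z)=f$, that is,
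\begin{equation}\label{eq:fix}
Lz=f-\cF(z_0)-Q(z),\qquad Q(z)=\cF(z_0+z)-\cF(z_0)-Lz.
\end{equation}

Set $t_\infty=t_0+\delta_0/2$ and $t_j=t_\infty-\delta_0/(2j)$ for $j\ge1$. Let $(\chi_j)_{j\ge1}$ be a partition of unity on $(-\infty,t_\infty)$, with $\supp\chi_1\subset(-\infty,t_2)$ and $\supp\chi_j\subset(t_{j-1},t_{j+1})$ for $j\ge2$. We choose it with derivatives of each order polynomially bounded in $j$. Let $\mathbb X\subset\E^s$ and $\mathbb Y\subset\F^s$ be the Banach spaces of elements that vanish for $t>t_\infty$ and have finite norm
\[
\|z\|_{\mathbb X}=\sup_je^{2j^3}\|\chi_jz\|_{\E^s},\qquad\|\sg\|_{\mathbb Y}=\sup_je^{3j^3}\|\chi_j\sg\|_{\F^s}.
\]

For $\sg\in\mathbb Y$ we apply Proposition~\ref{prop:lincontrol} to $\chi_j\sg$ on $[t_{j+1},t_{j+2}]$. The resulting pair has norm at most $e^{Cj^2-3j^3}\|\sg\|_{\mathbb Y}$, and its support meets that of $\chi_i$ only if $|i-j|\le2$. Summing over $j$, we obtain a bounded linear map $\sg\mapsto(\mathcal G\sg,f)$ from $\mathbb Y$ to $\mathbb X\times\cH^s$, with
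\[
L\mathcal G\sg=\sg+f,\qquad\supp f\subset[t_0,t_\infty]\times\overline\omega_1.
\]

Since $\cF$ is local in time, $\chi_jQ(z)$ does not change if $z_0$ and $z$ are multiplied by $\chi_{j-1}+\chi_j+\chi_{j+1}$, where $\chi_0=0$. This factor annihilates $z_0$ for $j\ge3$. As $\cF$ is smooth and $d\cF(0)=L$, we find, for $z$ and $z'$ small in $\mathbb X$,
\[
\|\chi_j(Q(z)-Q(z'))\|_{\F^s}\lesssim j^Ce^{-4(j-1)^3}\big(\eps+\|z\|_{\mathbb X}+\|z'\|_{\mathbb X}\big)\|z-z'\|_{\mathbb X}.
\]
Also $Q(0)=0$ and $\|\cF(z_0)\|_{\mathbb Y}\lesssim\eps$. For small $\eps$, the map $z\mapsto-\mathcal G(\cF(z_0)+Q(z))$ is thus a contraction of a ball of radius $C\eps$ in $\mathbb X$.

Its fixed point solves \eqref{eq:fix} with $\|f\|_s\lesssim\eps$. The function $z_0+z$ is $C^N$, agrees with $\check z$ to order $N$ at $t=0$, and vanishes for $t\ge t_\infty$. Since $\Psi_h=\Phi_t$ on $\overline\omega_1$, the control in the original variables is compactly supported in $(0,T)\times\omega$. \qed

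\section{Global controllability}\label{sec:global}

In this section $P$ also denotes $c\pa_t-k\Delta$ in the original variables. For a smooth family of interfaces $\Gamma^*$ on $[0,T]$, set
\[
E_\pm=\{t\in[0,T];\ \omega\cap\Omega_\pm^*(t)=\emptyset\}.
\]
These sets are compact, and they are disjoint because $\omega$ is open. A function is \emph{flat} on a set if it vanishes there with all its derivatives.

\begin{definition}
A \emph{relaxed trajectory} is a smooth pair $(\theta^*,\Gamma^*)$ on $[0,T]$ that satisfies the last three equations of \eqref{eq:stefan}, and such that $f^*_\pm=P\theta^*_\pm$ is flat on the lateral boundary of its phase and vanishes for $t$ near $\{0\}\cup E_\pm$.
\end{definition}

\subsection{Moving the source into the control region}

\begin{proposition}\label{prop:runge}
Let $(\theta^*,\Gamma^*)$ be a relaxed trajectory and let $N\ge2$. There are $C^N$ solutions of \eqref{eq:stefan}, with controls in $C_c^\infty((0,T)\times\omega)$, that equal $(\theta^*,\Gamma^*)$ near $t=0$ and whose final states converge to $(\theta^*,\Gamma^*)(T)$ in $C^N$.
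\end{proposition}

\begin{proof}
We may assume that $f^*$ is also flat at $t=T$. Indeed, if $T\notin E_\pm$, we solve $PW=f^*_\pm$, $W(T)=0$, as a formal series in $t-T$ on $D_\pm$. Its coefficients are flat on $\pa D_\pm$. We sum it by the Borel lemma, with support close to $t=T$, and we subtract the sum from $\theta^*_\pm$. The result is a relaxed trajectory with the same final state. Note that the functions $f_\pm^*$ together define $f^*\in C^\infty([0,T]\times\overline\Omega)$.

Choose open sets $I_\pm\subset(0,T)$, with closures disjoint from $\{0\}\cup E_\pm$, such that the time support of $f_\pm^*$ lies in $I_\pm\cup\{T\}$. Set
\[
\mathcal Q_\pm^\eta=\{(t,x);\ t\in I_\pm,\ x\in\Omega_\pm^*(t),\ \dist(x,\pa\Omega_\pm^*(t))>\eta\},\qquad\mathcal Q^\eta=\mathcal Q_+^\eta\cup\mathcal Q_-^\eta.
\]
For small $\eta$, every time slice of $\mathcal Q^\eta_\pm$ over $I_\pm$ is connected and meets $\omega$. Fix an even $s>2N+d+2$, and then a large integer $N'$. By flatness, truncating $f^*$ gives $f_\eta\in C_c^\infty(\mathcal Q^\eta)$ with $\|f^*-f_\eta\|_{C^{N'}}=O(\eta^2)$.

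Consider the functions $f-PW$, where $W,f\in C_c^\infty(\mathcal Q^\eta)$ and $\supp f\subset(0,T)\times\omega$. They are dense in $H_0^i(\mathcal Q^\eta)$ for every $i$. Indeed, a distribution that annihilates them solves the backward heat equation, so it is smooth, and analytic in $x$. It vanishes for $x\in\omega$, hence on every slice. We can thus choose $W$ and $f$ such that
\[
e_\eta:=f-PW-f^*=O(\eta^2)\quad\text{in }C^{N'}([0,T]\times\overline\Omega).
\]

The function $e_\eta$ vanishes near $t=0$. For $N'$ large, the map $z=(u,h)\mapsto e_\eta\circ\Psi_h$ and its differential are $O(\eta^2)$ from a fixed neighborhood of $0$ in $\E^s$ to $\cH^s$. By Proposition~\ref{prop:wp} and the contraction principle, the equation $\cF(z)=e_\eta\circ\Psi_h$ has a solution $z=O(\eta^2)$ in $\E^s$ that vanishes near $t=0$. It defines a solution $(\theta,\Gamma)$ of \eqref{eq:stefan} with source $f^*+e_\eta$.

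For small $\eta$ we have $\sup|h|<\eta$. Thus $\mathcal Q^\eta_\pm$ lies in the phase $\Omega_\pm$ of this solution, and $W$ vanishes near its interface, near $\pa\Omega$, and near $t=0$ and $t=T$. Therefore $(\theta+W,\Gamma)$ solves \eqref{eq:stefan} with source $f^*+e_\eta+PW=f$, and it has the same final state as $(\theta,\Gamma)$. We let $\eta\to0$.
\end{proof}

\subsection{Construction of relaxed trajectories}

\begin{proposition}\label{prop:relaxed}
Under the assumptions of Theorem~\ref{th:global}, there are relaxed trajectories that equal $(\theta^0,\Gamma^0)$ near $t=0$ and whose final states converge to $(\theta^1,\Gamma^1)(T)$ in $C^N$.
\end{proposition}

\begin{proof}
For small $\eps>0$, we first construct a smooth family $\Gamma^*$ and smooth functions $\Theta_\pm$ on its phases that satisfy the Dirichlet conditions
\begin{equation}\label{eq:dir}
\Theta_\pm=-H\ \text{ on }\Gamma^*(t),\qquad\Theta=\theta_b\ \text{ on }\pa\Omega,
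\end{equation}
and the following properties, for some $t_2<T$ independent of $\eps$:
\begin{enumerate}
\item[(a)] $(\Theta,\Gamma^*)=(\theta^0,\Gamma^0)$ near $t=0$;
\item[(b)] $P\Theta_\pm=0$ for $t$ near $E_\pm$, and $E_+=\emptyset$ in the one-phase case;
\item[(c)] on $[t_2,T]$ we have $\Gamma^*=\Gamma^1$, and $\Theta\to\theta^1$ in $C^\infty$ as $\eps\to0$.
\end{enumerate}
Fix $t_1<t_2<T$ close to $T$. Once $\Gamma^*$ is chosen equal to $\Gamma^0$ near $t=0$, we let $\Theta^0$ solve $P\Theta^0=0$ with \eqref{eq:dir} and with initial value $\theta^0(0)$. It equals $\theta^0$ near $t=0$, so it is smooth.

\emph{Case 1: every phase of the target meets $\omega$ at time $T$.} The same then holds on $[t_1,T]$. The isotopy provides $\Gamma^*$, equal to $\Gamma^0$ near $0$ and to $\Gamma^1$ on $[t_1,T]$, with $E_+=\emptyset$ in the one-phase case. We pass from $\Theta^0$ to $\theta^1$ by a cut-off in time within $(t_1,t_2)$.

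\emph{Case 2: $\omega\subset\Omega^1_+(T)$.} Then $\Omega^1_+(t)$ meets $\omega$ on $[t_1,T]$. Take an embedded arc from a point $x_0\in\Omega_-^1(t_1)$ to a point $x_1\in\omega\cap\Omega_+^1(t_1)$ that crosses $\Gamma^1(t_1)$ once, transversally. Take a vector field $Y$, supported near the arc, with $\exp(Y)x_0=x_1$ and $Y\cdot\nu\ge0$ on $\Gamma^1(t)$ for $t$ near $t_1$. Let $\alpha:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Set
\[
\Omega_\pm^*(t)=\exp\Big(\alpha\Big(\frac{t_1-t}\eps\Big)Y\Big)\Omega_\pm^1(t),\qquad t_1-2\eps\le t\le T,
\]
and use the isotopy to continue this family backward to $\Gamma^0$. For $t\ge t_1-2\eps$ we have $\Omega^1_-(t)\subset\Omega^*_-(t)$, and the curvature of $\Gamma^*(t)$ is bounded independently of $\eps$. Moreover $x_1\in\Omega^*_-(t)$ on $[t_1-2\eps,t_1-\eps]$, so this interval misses $E_-$.

We define $\Theta_+$ as in Case~1. For $t>t_1-2\eps$, let $\Theta'$ solve $P\Theta'=0$ in $\Omega^*_-(t)$ with \eqref{eq:dir}. As initial value we take $\theta_-^1(t_1-2\eps)$ extended by zero. The function $\Theta'$ is smooth after the initial time, and it is bounded uniformly in $\eps$ by the maximum principle. We define $\Theta_-$ by passing from $\Theta_-^0$ to $\Theta'$ within $(t_1-2\eps,t_1-\eps)$. Then (a) and (b) hold.

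To check (c), set $U=\Theta'-\theta^1_-$ in $\Omega_-^1(t)$. It is a uniformly bounded solution of the heat equation, and it vanishes at $t=t_1-2\eps$. For a fixed $\zeta\in C_c^\infty(\Omega_-^1(t_1))$ and small $\eps$, the local energy inequality gives
\[
\frac{c_-}2\int\zeta^2U(t_1)^2\,dx\le k_-\int_{t_1-2\eps}^{t_1}\int|\nabla\zeta|^2U^2\,dx\,dt=O(\eps).
\]
Since $U$ is uniformly bounded, it follows that $U(t_1)\to0$ in $L^2(\Omega^1_-(t_1))$. For $t\ge t_1$ the boundary values of $U$ vanish. By parabolic regularity $U\to0$ in $C^\infty$ on $[t_2,T]$, which is (c).

\emph{Correction along the boundary.} Set $\rho=V+\jump{k\pa_\nu\Theta}$ on $\Gamma^*$. It vanishes near $t=0$. Write $1=\chi_+(t)+\chi_-(t)$ with $\chi_\pm$ smooth and zero near $E_\pm$; in the one-phase case $\chi_+=1$. We look for $W_\pm$ such that $P(\Theta_\pm+W_\pm)$ is flat on the lateral boundary and
\[
W_\pm=0,\quad k_\pm\pa_\nu W_\pm=\mp\chi_\pm\rho\quad\text{on }\Gamma^*(t),\qquad W_\pm=\pa_\n W_\pm=0\quad\text{on }\pa\Omega.
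\]
The lateral boundary is noncharacteristic. Hence these conditions determine the Taylor series of $W_\pm$ in the normal variable, and each coefficient is a differential expression in $\chi_\pm\rho$ and $P\Theta_\pm$. The coefficients vanish for $t$ near $\{0\}\cup E_\pm$. By (c), each of them tends to $0$ in $C^\infty$ on $[t_2,T]$, since $\chi_\pm$ can be chosen independent of $\eps$ there.

We sum the series by the Borel lemma. For the terms of degree at most $N$ we use cut-offs that are independent of $\eps$ near $t=T$. For the others we use cut-offs so narrow that their sum is at most $\eps$ in $C^N$. Then $(\Theta+W,\Gamma^*)$ is a relaxed trajectory, and $W(T)\to0$ in $C^N$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:global}}

The first part follows from Propositions~\ref{prop:runge} and~\ref{prop:relaxed}.

For the second part, note that nondegeneracy is an open condition in time. Hence there are times $0<T'<t_0<T$ such that $(\theta^1,\Gamma^1)$ is defined near $[T',T)$ and is nondegenerate at $t_0$. If $T'$ is close to $T$, then $\Gamma^1(T')$ is isotopic to $\Gamma^0(0)$. Let $N_1$ be given by Theorem~\ref{th:local} on $[T',T]$. The first part, applied on $[0,T']$, gives a $C^{N_1}$ solution whose control vanishes near $T'$ and whose final state is as close as we wish to $(\theta^1,\Gamma^1)(T')$ in $C^{N_1}$. Theorem~\ref{th:local} continues it to the required solution on $[0,T]$. \qed

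\appendix

\section{Two technical proofs}

\subsection{Proof of Proposition~\ref{prop:wp}}\label{app:wp}

We first solve $\mathcal L(u,h)=(F,G_\pm,G_1+G_2)$ for
\[
F\in L^2,\qquad G_\pm\in\cH^{3/2},\qquad G_1\in\cH^{1/2},\qquad G_2\in L^2H^1,
\]
with a bound on the solution norm $\|u\|_2+|\Lambda h|_{3/2}+|\pa_th|$.

\emph{A model problem.} Freeze the metric at a time $t'$, and take $X_\pm=0$, $j_\pm=0$, $B_\pm=k_\pm$, $R=0$. Call the resulting operator $\mathcal L_0$. We consider functions on $(-\infty,t'+\delta)$ that vanish before $t'$, with $\delta\le1$. By the trace theorem we may assume $G_\pm=G_1=0$. Then $u$ has a single trace $q=-\Lambda h$, and the problem reads, at each time,
\[
\int_Dc\,\pa_tu\,\zeta+\int_\Sigma\Lambda^{-1}\pa_tq\,\zeta+\int_Dk\nabla u\cdot\nabla\zeta=\int_DF\zeta-\int_\Sigma G_2\zeta .
\]
Here $\zeta$ ranges over the space $\mathsf V$ of functions in $H^1(D)$ that have a single trace on $\Sigma$ and vanish on $\pa\Omega$.

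Let $\mathsf H=L^2(D)\times H^{-1}(\Sigma)$, with squared norm $\int cu^2+\int q\Lambda^{-1}q$. The map $\zeta\mapsto(\zeta,\zeta_{|\Sigma})$ embeds $\mathsf V$ densely in $\mathsf H$. The closed form $\int k|\nabla u|^2$ defines a nonnegative selfadjoint operator $\mathsf A$ on $\mathsf H$, and the problem becomes
\[
(\pa_t+\mathsf A)(u,q)=(F/c,-\Lambda G_2)\in L^2\mathsf H.
\]
By the spectral theorem it has a unique solution with $\pa_t(u,q)\in L^2\mathsf H$ and $u\in L^2\mathsf V$. Thus $\Delta_gu\in L^2$ and $\jump{k\pa_ru}=G_2-\pa_th\in L^2H^1$. Elliptic regularity for the transmission problem, or for the Neumann problem in the one-phase case, gives $u\in L^2H^2(D)$. So $u\in\cH^2$ and $\Lambda h\in\cH^{3/2}$. The bounds are uniform in $t'$ and $\delta$.

\emph{Perturbation.} For functions that vanish before $t'$, the $\cH^{s'}$-norm is $o(1)$ times the $\cH^s$-norm as $\delta\to0$, if $s'<s$. A smooth family of operators that vanishes at $t'$ also contributes $o(1)$. Both facts follow from the Poincar\'e inequality in $t$ and interpolation. The solution norm controls $|h|_2$. Therefore the terms due to the variation of the metric, and
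\[
\|Xu\|,\qquad|j_\pm h|_{3/2},\qquad|Rh|_{1/2}\lesssim|\Lambda h|_{1/2},\qquad|(B-k)\pa_ru|_{L^2H^1}\lesssim|\pa_ru|,
\]
are all $o(1)$ times the solution norm. For small $\delta$, uniformly in $t'$, the operator $\mathcal L$ is a small perturbation of $\mathcal L_0$, and a Neumann series gives existence and uniqueness on $(t',t'+\delta)$.

We multiply this solution by a cut-off equal to $1$ up to $t'+\delta/2$ and subtract its image from the data. The remaining data vanish before $t'+\delta/2$. Finitely many such steps give existence, uniqueness, the support property, and \eqref{eq:wp}, on any interval $(0,T')$. If $G_2=0$, the third equation gives $\pa_th\in\cH^{1/2}$. This proves the case $s=0$.

\emph{Higher regularity.} Assume the result for $s-2$, and let $\mathcal Lz\in\F^s$. Then $z=(u,h)\in\E^{s-2}$. The backward difference quotients of $z$ in time have data bounded in $\F^{s-2}$, so $\pa_tz\in\E^{s-2}$.

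Suppose that $u\in L^2H^i$ and $\Lambda h\in L^2H^{i-1/2}$, with $i\in\{s,s+1\}$; this holds for $i=s$. The equations give
\[
\Delta_gu\in L^2H^{i-1},\qquad\jump{k\pa_ru}\in L^2H^{i-1/2},
\]
and also $\jump u\in L^2H^{i+1/2}$ in the two-phase case. Elliptic regularity gives $u\in L^2H^{i+1}$, and then the second equation gives $\Lambda h\in L^2H^{i+1/2}$. After two such steps we have $u\in\cH^{s+2}$ and $h\in\cH^{s+3/2}$. The two interface equations then yield $\Lambda h\in\cH^{s+3/2}$ and $\pa_th\in\cH^{s+1/2}$. \qed

\subsection{Proof of Lemma~\ref{lem:basic}}\label{app:basic}

Set $\Upsilon=\mu^2|\nabla\varphi|^2+ab'$, $\rho=\beta e^{\beta\psi}|\nabla\psi|^2$ and $\varkappa=\Delta_g\varphi+\rho$. Define
\[
Sv=-\Delta_gv-\Upsilon v,\qquad Av=\cA v+\mu\varkappa v.
\]
Then, pointwise,
\[
k^{-1}e^{\mu\varphi}(P-cb')p=Sv+Av+O(|\nabla v|+\mu|v|).
\]
Let $\varphi''$ be the Hessian of $\varphi$. Integrations by parts give
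\begin{align*}
(-\Delta_gv,Av)={}&\mu\iint\big(2\varphi''(\nabla v,\nabla v)+\rho|\nabla v|^2\big)+O\big(\|\nabla v\|^2+\mu^2\|v\|^2\big)\\
&+\iint_{\pa\mathcal D}\Big(\mu\pa_\n\varphi\big(|\nabla'v|^2-(\pa_\n v)^2\big)-\pa_\n v\,(a\pa_tv+\mu\varkappa v)\Big),\\
(-\Upsilon v,Av)={}&\mu^3\iint\big(2\varphi''(\nabla\varphi,\nabla\varphi)-\rho|\nabla\varphi|^2\big)v^2-\mu\iint_{\pa\mathcal D}\Upsilon\,\pa_\n\varphi\,v^2\\
&+O\big((\mu^2+\mu\sigma^2+\sigma^3)\|v\|^2\big).
\end{align*}
The remainders contain the time derivatives of the metric and the term with $b''$. The boundary terms add up to $\cB(v)$.

Since $\varphi''=e^{\beta\psi}(\beta\,d\psi\otimes d\psi+\psi'')$, the two interior integrands are bounded below by
\[
e^{\beta\psi}\big(\beta|\nabla\psi|^2-C\big)|\nabla v|^2\qquad\text{and}\qquad e^{3\beta\psi}|\nabla\psi|^2\big(\beta|\nabla\psi|^2-C\big)v^2,
\]
with $C$ independent of $\beta$. Both coefficients are positive on $\mathcal K$ for large $\beta$. We then use
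\[
\|Sv+Av\|^2\ge\|Av\|^2+2(Sv,Av).
\]
For $\mu\ge C\sigma$ with $C$ large, the remainders and the difference between $Av$ and $\cA v$ are absorbed by $\mu^3\|v\|^2+\mu\|\nabla v\|^2$. \qed

\end{document}
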